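# Gamma conjecture II and full exceptional collections for flag varieties and GKM varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety on which a torus acts with finitely many fixed points and finitely many one-dimensional orbits. We prove that the big quantum cohomology of $X$ converges and is generically semisimple, that $D^b(X)$ has a full exceptional collection, and that $X$ satisfies Gamma conjecture II. In particular, all three parts of Dubrovin's conjecture hold for every flag variety $G/P$. The main tool is a Hartogs theorem for families of exceptional collections.

## 1. Introduction

Kim [K] identified the quantum differential equations of $G/B$ with the quantum Toda lattice. Mare [Ma] derived the resulting relations from a few formal properties of flat sections at the large radius limit. The global behaviour of such flat sections is the subject of Dubrovin's conjecture [D] and of its refinement, Gamma conjecture II [GGI, CDG].

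Let $\nu=\dim X$. Suppose the big quantum cohomology converges and is semisimple at a point $\mathbf t$. Let $u_1,\dots,u_N$ be the eigenvalues of multiplication by the Euler field, and $\Psi_i$ the normalized idempotents. A phase $\theta$ is *admissible* if $e^{i\theta}$ is parallel to no nonzero $u_i-u_j$. Every $E\in D^b(X)$ defines a flat section of the Dubrovin connection,
$$s_E=(2\pi)^{-\nu/2}L(\mathbf t,z)\,z^{-\mu}z^{c_1}\big(\widehat\Gamma_X\,\mathrm{Ch}(E)\big).$$
Here $L$ is Givental's fundamental solution, $\mu$ is the grading operator, and $\mathrm{Ch}=\sum_p(2\pi i)^p\mathrm{ch}_p$.

Call $X$ a *GKM variety* if it is smooth and projective and has a torus action with finitely many fixed points and one-dimensional orbits.

**Theorem.** *Let $X$ be a GKM variety, not necessarily Fano.*

1. *The big quantum cohomology of $X$ converges near the large radius limit and is generically semisimple.*
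2. *$D^b(X)$ has a full exceptional collection.*
3. *Gamma conjecture II holds. That is, for every semisimple point $\mathbf t$ and admissible phase $\theta$, there is a full exceptional collection $E_1,\dots,E_N$ such that*
$$e^{u_i/z}s_{E_i}\to\Psi_i\qquad\text{as }z\to0,\quad|\arg z-\theta|<\tfrac\pi2+\varepsilon .$$

By [GGI, Prop. 4.6.6] this has the following consequence.

**Corollary.** *Dubrovin's conjecture holds in full for every $G/P$. The Stokes matrix is the Gram matrix of a full exceptional collection, and the central connection matrix is given by the classes $\widehat\Gamma_X\mathrm{Ch}(E_i)$.*

**Previous results.** Part 1 is due to Iritani [I1] for toric varieties, and was recently proved for $G/P$ by Li, Liu, Yu and Zhang [LLYZ]. Part 2 is due to Kawamata [Ka] for toric varieties and to Samokhin and van der Kallen [SK] for $G/P$. These results give the qualitative first part of Dubrovin's conjecture for $G/P$.

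Part 3 was known for type A Grassmannians [GGI, CDG], quadrics [HK], toric Fano varieties [FZ], del Pezzo surfaces [HKLSu], and some further examples such as Milnor hypersurfaces [HKLSo]. To my knowledge it was open for general $G/P$, and already for $G/B$.

Parts 1 and 2 are also new in this generality. They cover, for example, all smooth Schubert varieties and all regular semisimple Hessenberg varieties. We do not use [LLYZ], [SK] or a mirror of $X$. We do not determine whether our collection on $G/P$ is a mutation of the one in [SK].

**Outline.** We work equivariantly for a two-dimensional torus, with parameter $\lambda\in\mathbb C^2$, and fix a small Novikov parameter. On a spherical shell in $\mathbb C^2$, the theory is governed by the fixed points and the invariant curves. There we construct infinite exceptional collections in the equivariant derived category (§4).

Moving from the shell to $\lambda=0$ mutates these collections. The difficulty is that Ext groups of Euler characteristic zero might accumulate along the way. We exclude this by a maximum principle, which gives a Hartogs extension theorem (§3). Near $\lambda=0$, the resulting estimate forces the collection to descend to $D^b(X)$ (§5). The asymptotics are checked on the shell and propagate by the identity theorem (§6).

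Several ideas come from elsewhere. The support condition in §3 is modelled on Kontsevich–Soibelman [KS]. The spaces attached to straight segments are modelled on the soliton spaces of Cecotti–Vafa and Gaiotto–Moore–Witten [GMW]. The gluing in §4 adapts the windows of [HL], in the spirit of Maulik–Okounkov's stable envelopes. Equivariant Stokes bases of projective spaces were studied by Tarasov–Varchenko [TV].

## 2. Equivariant quantum cohomology

Assume $X$ is connected and $\nu>0$. The GKM condition says that the tangent weights at each fixed point are nonzero and pairwise independent. This persists under a generic homomorphism from $(\mathbb C^*)^2$, so we assume $T=(\mathbb C^*)^2$.

Let $M$ be the character lattice, $t^n$ the character $n\in M$, and $\mathfrak t=\operatorname{Lie}T$. For $\lambda\in\mathfrak t$ we often write $w$ for $w(\lambda)$. Let $\Lambda$ be the locus where $M(\lambda)$ lies in a real line. The *walls* are the lines $\{w=0\}$, where $w$ is a tangent weight.

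Let $N=|X^T|$. Each tangent weight $w$ at $x\in X^T$ belongs to an invariant $\mathbb P^1$, called an *edge*, joining $x$ to another fixed point $x'$. Fix an equivariant ample class $H$. Then $H_x-H_{x'}=dw$, where $d>0$ is the degree of the edge.

### 2.1. Localization and convergence

Let $\phi_i$ be a homogeneous basis of $H_T^*(X)$ over $\mathbb C[\mathfrak t]$, and put $\tau=\sum\tau^i\phi_i$. We weight curves by $Q^{\deg_H}$. The fundamental solution $L$ is defined by
$$(La,a')=(a,a')+\sum\frac{Q^d}{m!}\Big\langle\frac a{-z-\psi},\tau,\dots,\tau,a'\Big\rangle_{0,m+2,d}.$$
It satisfies
$$z\partial_iL=-\phi_i\star L,\qquad zQ\partial_QL=-H\star L+LH,\qquad(L(-z)a,L(z)a')=(a,a').$$

Put $L_x=L[x]$ and $\mathsf G(w)=z^{w/z}\Gamma(w/z)$. Virtual localization writes $L_x$ as a sum over decorated trees. We use two standard consequences [G, §2].

First, as formal series in $Q$ and $\tau$,
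$$L_x=e^{-v_x/z}\Big([x]+\sum_{w}\sum_{k\ge1}\frac{r_{w,k}}{z-w/k}\Big),\qquad v_x=\tau|_x+O(Q).\tag{2.1}$$
Here $w$ runs over the weights at $x$, and $v_x$ and $r_{w,k}$ do not depend on $z$.

Second, the polar part of $L_x$ at $z_0=w/k$ is the contribution of the $k$-fold cover of the edge:
$$\frac{Q^{kd}}{z_0-z}\cdot\frac{(-1)^kw}{k\,(k!)^2z_0^{2k}}\cdot\Big(\prod_j\frac{\mathsf G(w_j')}{\mathsf G(w_j)}\;L_{x'}\Big)\Big|_{z=z_0}.\tag{2.2}$$
Here $w_j$ and $w_j'$ are the normal weights of the edge at $x$ and $x'$.

Fix a small closed ball $K\subset\{1<|\lambda|<4\}$ disjoint from $\Lambda$.

**Lemma 2.1.** *For small $Q$ and $\tau$, the product $\star$ converges on $|\lambda|\le5$. There $L$ is meromorphic for all $z\ne0$, with poles only along $z=w/k$. For $\lambda\in K$ we have $|r_{w,k}|\le C2^{-k}$.*

*Proof.* Let $\lambda\in K$. The normal weights of a $k$-fold cover of an edge lie in a fixed compact set avoiding $0$, and $k^{2k}/(k!)^2\le e^{2k}$. So the edge contributes at most $C^k$.

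A vertex with $p$ edges and $m$ markings contributes $\prod\omega_j^{-1}\,(\sum\omega_j^{-1})^{p+m-3}$, where $\omega_j=w_j/k_j$, times factors bounded by $C^{p+m}$. Since $s^j\le j!\,e^s$, this is at most $C^{p+m}\,p!\,m!\,e^{C\sum k_j}$. For $z$ in a bounded set, the descendant insertion adds a factor at most $Ce^{C/|z|}$, or a single factor $(w/k-z)^{-1}$.

Counting plane trees gives $\sum\prod p!/|\mathrm{Aut}|\le C^d$, summed over trees of degree $d$. Hence $L_x$ converges absolutely for small $Q,\tau$, and
$$|L_x|\le Ce^{C/|z|}\big(1+\operatorname{dist}(z,\{w/k\})^{-1}\big).$$

So $\star$ converges for $\lambda\in K$. Its coefficient of $Q^d\tau^m$ is a polynomial in $\lambda$ of degree $O(1+d+|m|)$. A polynomial of degree $D$ bounded by $1$ on $K$ is bounded by $C^D$ on $|\lambda|\le5$. This proves convergence there, after shrinking $Q$ and $\tau$. The estimate applies to each curve class separately, so it gives convergence near the large radius limit. (A similar passage to $\lambda=0$ is used in [LLYZ].)

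The equation in $Q$ has a regular singularity at $Q=0$. By the Frobenius method, $L$ converges on the whole $Q$-disc and is meromorphic in the parameters, with poles only at resonances $kz=H_x-H_{x'}$, $k\neq0$. By (2.1), the only actual poles are those stated.

Letting $z\to0$ coefficientwise in (2.1) shows that $\partial_iv_x$ and $H_x+Q\partial_Qv_x$ are the eigenvalues of $\phi_i\star$ and $H\star$ on the idempotent belonging to $x$. At $Q=0$ this idempotent is holomorphic wherever the weights at $x$ are nonzero. So $v_x$ converges for small $Q$, uniformly on compact subsets of that set. Now (2.2) gives $|r_{w,k}|\le C(CQ)^k$ on $K$. ∎

### 2.2. Critical values and semisimplicity

From now on $Q>0$ is sufficiently small. Put
$$u_x=v_x+H_x\log Q+\sum_w(w-w\log w),$$
summed over the weights at $x$. Write $b=(\tau,\lambda)$. Let $\Delta(b)$ be the discriminant of the trace form of $\star_b$, and set
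$$B=\{|\tau|<\varepsilon,\ |\lambda|<5,\ \Delta\ne0\}.$$
This set is connected and contains the points with $\lambda\in K$.

For a cocharacter $k$, the shift operator has the form $S_k(z)e^{-z\partial_k}$, where $\partial_k$ differentiates in $\lambda$. By [I2, §3], the coefficients of $S_k(z)$ are polynomial in $(\lambda,z)$, and the operator commutes with the quantum connection. Moreover, it multiplies $L_x/\prod w$ by a rational function. After normalization by a power of $Q$, the value of that function at $z=0$ is $Q^{-H_x(k)}\prod w^{w(k)}$.

This intertwining property and Lemma 2.1 show that $S_k(z)$ converges on an open set of $(\lambda,z)$. The degree argument above extends convergence to $z=0$, $|\lambda|\le5$. So $S_k(0)$ is multiplication by a holomorphic element $S_k$, the Seidel element. By (2.1), its eigenvalues are $e^{-\partial_ku_x}$. We use this for a basis of cocharacters and their negatives, and obtain a homomorphism $k\mapsto S_k$ into the invertible elements.

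For $b\in B$, let $P_b$ be the set of pairs $(p,\sigma)$, where $p$ is a character of the quantum algebra and $\sigma\in\mathfrak t^*$ satisfies $e^{-\sigma(k)}=p(S_k)$ for all $k$. Let $n\in M$ act by $\sigma\mapsto\sigma-2\pi in$. Then $P\to B$ is a local system of free $M$-sets with $N$ orbits. Using complex degrees, define
$$Z(p,\sigma)=p\Big(c_1^T+\sum(1-\deg\phi_i)\tau^i\phi_i\Big)+\sigma(\lambda).$$

For $\lambda\in K$, homogeneity and the divisor equation show that these functions are exactly the $u_x-2\pi i\,n(\lambda)$. By analytic continuation,
$$dZ=\sum p(\phi_i)\,d\tau^i+\sigma(d\lambda),\qquad Z(a+n)=Z(a)-2\pi i\,n(\lambda)\tag{2.3}$$
on all of $P$. Choose one function $Z_j$ from each orbit. Then $(Z_1,\dots,Z_N,\lambda)$ are local coordinates on $B$, and the $\partial/\partial Z_j$ are the idempotents.

*Proof of part 1.* Near $b=0$ choose a holomorphic logarithm $\log S_k=\sum l^i\phi_i$. By (2.3), the holomorphic vector field $\partial_k+\sum l^i\partial_i$ has constant coefficients in the coordinates $(Z_j,\lambda)$. Its flow therefore preserves the multiplication on the slices $\lambda=\mathrm{const}$. This holds on $B$, and hence everywhere by continuity.

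The flows for a basis of cocharacters carry a neighbourhood of $0$ in the slice $\lambda=0$ onto an open subset of any nearby slice. A generic slice is generically semisimple, so the slice $\lambda=0$ is too. ∎

At $\lambda=0$, the $Z_j$ are the eigenvalues $u_j$ of the Euler field at $\mathbf t=\tau+H\log Q$.

### 2.3. Near a wall

**Lemma 2.2.** *Let $F$ be an edge of degree $d$ from $x$ to $x'$, with weight $\alpha$ at $x$. Work near a nonzero point of the wall $\alpha=0$. Choose logarithms of the normal weights which match at $x$ and $x'$. There are functions $g_0,g_1$, holomorphic in $(Q,\tau,\lambda)$ including at $Q=0$, such that $u_x$ and $u_{x'}$ are critical values of*
$$\mathcal W(s)=g_0+H_x\log Q+e^s+qe^{-s}-\alpha s,\qquad\log q=d\log Q+g_1 .$$
*For $|q|\ll|\alpha|^2$ they correspond to $s\approx\log\alpha$ and $s\approx\log q-\log(-\alpha)$.*

*Proof.* Localize with respect to $(\ker\alpha)^0$, retaining $T$-equivariance. The restriction to $F$ of the $J$-function of $X$, expanded at $z=0$, lies on the Lagrangian cone of $F$ twisted by the inverse Euler class of its normal bundle [FL, §3]. Indeed, the branches leaving the vertex that carries the descendant contribute an input regular at $z=0$. Only weights that are nonzero on the wall are inverted.

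By quantum Riemann–Roch [CG], this cone is obtained from the untwisted cone of $F$ by multiplication by the Stirling series of the normal weights. The polar part of the logarithm of that series is $\sum(w_j-w_j\log w_j)/z$.

Compare the exponential factors in (2.1) for $X$ and for $F$. It follows that $u_x$ and $u_{x'}$ equal the corresponding functions of $F=\mathbb P^1$ at some parameter in $H_T^*(F)$. Write its restrictions to $x$ and $x'$ as $g_0$ and $g_0-\alpha g_1$. Then $g_0,g_1$ are formal series in $(Q,\tau)$ whose coefficients are regular at generic points of the wall. The quantum relation $[x]\star([x]-\alpha)=q$ of $\mathbb P^1$ identifies its functions $u$ with the critical values of $\mathcal W$.

Off the wall, the implicit function theorem determines $g_0,g_1$ from $v_x,v_{x'}$. So their coefficients are holomorphic on a fixed small disc $|\alpha|\le\rho$, and the series converge on its boundary. By the maximum principle they converge on the disc. ∎

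Thus, near a wall, $P=\bigsqcup_FP_F$, where $F$ runs over the points and edges that are components of $X^{(\ker\alpha)^0}$. For an edge, $P_F$ consists of pairs $(s,n)$ with $\mathcal W'(s)=0$, modulo $(s+2\pi i,n)\sim(s,n+\alpha)$. On such a pair, $Z=\mathcal W(s)-2\pi i\,n(\lambda)$.

On $B$ we have $\alpha^2+4q\ne0$. Otherwise a difference of two of the coordinates $Z_j$ would have vanishing differential.

### 2.4. The Gamma sections

For $E\in D^b_T(X)$, let $\mathrm{ch}_x(E)$ be the character of the derived fibre $E|_x$, evaluated at $t^n=e^{2\pi in(\lambda)/z}$. Define
$$s_E=(2\pi z)^{-\nu/2}\sum_xL_x\,Q^{-H_x/z}\,\mathrm{ch}_x(E)\prod_w\mathsf G(w).\tag{2.4}$$

**Lemma 2.3.** *The section $s_E$ is holomorphic in $(\tau,\lambda,\log z)$, and at $\lambda=0$ it is the section of §1. Moreover,*
$$\big(s_E(e^{-\pi i}z),s_{E'}(z)\big)=\chi_T(E,E'),\tag{2.5}$$
*with the same substitution for $t^n$.*

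*Proof.* Formula (2.4) is the localization of $L$ applied to the equivariant Gamma class, Chern character and exponential factors. These are holomorphic along the walls and near $\lambda=0$. So the only possible poles are along $z=w/k$.

There the term of $x$ has a pole from $L_x$, given by (2.2). The term of $x'$ has a pole from $\mathsf G(-w)$, with polar part
$$\frac{(-1)^kz_0^{-k}\,w}{k!\,k^2\,(z-z_0)}.$$
At $z_0$ we have $\mathsf G(w)=z_0^k(k-1)!$ and $Q^{kd-H_x/z_0}=Q^{-H_{x'}/z_0}$. So the sum of the two polar parts is a multiple of $\mathrm{ch}_{x'}(E)-\mathrm{ch}_x(E)$. This vanishes when $t^w=1$.

Formula (2.5) follows from the unitarity of $L$, the reflection formula for $\Gamma$, and localization in $K$-theory. ∎

## 3. A Hartogs theorem for exceptional collections

In this section $\lambda\ne0$. Locally we identify $B$ with an open subset of the vector space with coordinates $(Z_1,\dots,Z_N,\lambda)$. We write $\operatorname{Hom}^\bullet$ for the total Ext group in $D^b_T(X)$.

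### 3.1. Periodic collections

A *charge* $\gamma$ is an $M$-orbit of ordered pairs $(a,c)$ of distinct elements of $P$. It is *pure* if $c\in a+M$. Put $Z_\gamma=Z(c)-Z(a)$ and $\|\gamma\|=\|dZ_\gamma\|$. Locally these norms are bounded below, and only finitely many lie below any given bound.

We picture $a\in P$ as a marked point at $Z(a)\in\mathbb C$. Given a phase $\theta$, "to the right" means in the direction $e^{i\theta}$, and the *height* of $a$ is $y(a)=-\operatorname{Im}(e^{-i\theta}Z(a))$. Thus
$$y(a+n)=y(a)+2\pi n(\xi),\qquad\xi=\operatorname{Re}(e^{-i\theta}\lambda).$$

A *collection* is a family $E=(E_a)_{a\in P}$ of exceptional objects generating $D^b_T(X)$, with $E_{a+n}=E_a\otimes t^n$. We ignore shifts. An *arrow* is a charge $(a,c)$ with $\operatorname{Hom}^\bullet(E_a,E_c)\ne0$. There are finitely many arrows, since $X$ is proper.

The collection is *positive* at $(b,\theta)$ if every arrow strictly increases height. This is an open condition. The arrows then generate a partial order $\prec$ on $P$ with finite intervals $[a,c]$.

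Suppose exactly one arrow $\gamma$ becomes horizontal, that it is not pure, and that $Z_\gamma\ne0$. In each pair belonging to $\gamma$, keep the object on the right and mutate the other through it. The result is positive just beyond the crossing. We call this a *simple mutation*.

### 3.2. Arc functions

Let $E$ be positive, and let $P'\subset P$ be finite with distinct marked points. Move these points in the plane, mutating by the above rule whenever two exchange heights. This is the usual braid action on exceptional sequences.

Let $\delta$ be an embedded arc joining two of the points and avoiding the others. Move the points until $\delta$ is a short segment whose ends are consecutive in height. Let $f_{P'}(\delta)$ be the dimension of $\operatorname{Hom}^\bullet$ between the two resulting objects. Two such motions differ by moving the pair as a unit and rotating it. Neither operation changes this dimension, so $f_{P'}$ is well defined. It has the following properties.

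**(A1)** If $f(\delta)=0$, then $f$ is invariant under the full twist along $\delta$. Indeed, the twist does not change the sequence.

**(A2)** Let $\delta^\pm$ be obtained by pushing a concatenation $\delta_1\delta_2$ off its middle marked point to either side. Then $f(\delta^+)=f(\delta^-)$ unless $f(\delta_1)f(\delta_2)\ne0$. This is the mutation triangle for three consecutive objects.

**(A3)** Let a convex region contain finitely many marked points, and fix a direction. Choose a preferred monotone arc in the region for each pair that admits one. If some monotone arc in the region from $a$ to $c$ has $f\ne0$, then $a$ and $c$ are joined by a monotone chain of preferred arcs with $f\ne0$. To see this, change sides one point at a time, use (A2), and induct on the number of intermediate points.

Call $b$ *regular* if $b\notin\Lambda$ and $Z$ is injective. Then $Z(P)$ is discrete. Off $\Lambda$, the non-regular points form a locally finite union of complex hyperplanes $Z_\gamma=0$.

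**Lemma 3.1.** *At a regular point, $f_{P'}(\delta)$ is independent of $P'$ once $P'$ is large. The limit $f_E(\delta)$ is unchanged by simple mutations, and by isotopies of discrete configurations, periodic or not, along which $E$ stays positive.*

*Proof.* Take a rectangle containing $\delta$. Let $P_0$ be the union of the intervals between its marked points, and let $P'\supset P_0$.

Move a point of $P'\setminus P_0$ vertically upward if it is higher than the rectangle or succeeds an element of $P_0$. Move the other points of $P'\setminus P_0$ downward. This preserves positivity, and no point enters the rectangle. Collisions are avoided by a small horizontal perturbation. Eventually these points are too high or too low to play a role, so $f_{P'}(\delta)=f_{P_0}(\delta)$.

The set $P_0$ can be chosen locally constant along an isotopy. So both invariance statements reduce to the finite case. ∎

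An *arc function* is a function on arcs obtained from some $f_E$ by transport through regular points. It satisfies (A1)–(A3).

A charge is *active* at a regular point if $f\ne0$ on its straight segment, for some choice of small detours around the marked points on that segment. It *splits* if marked points subdivide its segment into at least two active charges. Applying (A3) to a thin neighbourhood of the segment gives:

**(W1)** Activity of a charge is a closed condition on regular points. If the charge is active at $b$ and inactive at points arbitrarily near $b$, then it splits at $b$.

Now let $E$ be positive. A height-monotone arc from $a$ to $c$ that passes to the right of all other points of $P'$ has $f_{P'}=\dim\operatorname{Hom}^\bullet(E_a,E_c)$. Use these arcs, and then the straight segments, as the preferred arcs in (A3). We obtain:

**(W2)** For $f_E$, every active charge is, up to reversal, a concatenation of arrows. Every arrow is a concatenation of active charges that increase height.

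In particular, a height-monotone arc with $f_E\neq0$ has comparable ends. By (A2), the points outside $[a,c]$ can therefore be moved across any such arc from $a$ to $c$, and then removed as in Lemma 3.1. This gives:

**(W3)** On height-monotone arcs from $a$ to $c$, we have $f_E=f_{[a,c]}$. The value depends only on which points of $[a,c]$ lie to the left of the arc.

### 3.3. Structures

At a point of $\Lambda$, the real line containing $2\pi iM(\lambda)$ is the *period line*. It divides the circle of phases into two open half-circles.

**Definition.** A *structure* on an open set $\Omega\subset B\setminus\{\lambda=0\}$ is a transport-invariant family of arc functions at the regular points of $\Omega$, with two properties.

- **(S)** Near every point of $\Omega$ there is a constant $C$ such that $\|\gamma\|\le C|Z_\gamma|$ for all active $\gamma$.
- **(F)** For each $b\in\Omega\cap\Lambda$ and each of the two half-circles, there is a collection $E$, positive at $b$ for a phase in that half-circle, with $f=f_E$ near $b$.

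By (W2), $f_E$ satisfies (S) wherever $E$ is positive. We also need the following observation.

**(O)** Work near a compact subset of $\Lambda$, with phases bounded away from the period line. A horizontal charge then satisfies $|Z_\gamma|\le C_1+\epsilon\|\gamma\|$, where $\epsilon\to0$ as we approach $\Lambda$. For pure charges one can take $C_1=0$. So, close enough to $\Lambda$, the horizontal charges satisfying (S) with a given constant form a finite set, and none of them is pure.

**Lemma 3.2.** *Let $b$ be a generic point of $\Lambda$, and let $E$ be positive at $(b,\theta')$. For a generic $\theta$ in the same half-circle, there is a collection $E'$ positive at $(b,\theta)$ with $f_{E'}=f_E$ near $b$.*

*Proof.* By genericity, a non-pure charge is parallel at $b$ only to itself and its reverse. Rotate the phase from $\theta'$ to $\theta$.

Suppose an arrow becomes horizontal. By (W2), it is a concatenation of charges active near $b$, each of which is a concatenation of arrows. So all of these charges are horizontal. By (O) and genericity they equal one non-pure charge, which must be the arrow itself. Perform the simple mutation and continue. By (O), this happens finitely often. ∎

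**Lemma 3.3 (identity principle).** *Two structures on a connected open set that agree on a nonempty open subset are equal.*

*Proof.* Off $\Lambda$ this follows by transport, so it suffices to cross $\Lambda$ at a generic point. By Lemma 3.2, the structures there are $f_E$ and $f_{E'}$, with $E$ and $E'$ positive for the same phase. Suppose they agree on one side.

Order $P$ by the arrows of both collections. Let $P'$ be finite and closed under intervals. At a generic point on the given side, move all of $P\setminus P'$ far up or down, as in Lemma 3.1. This is an isotopy of discrete configurations that keeps both collections positive. After it, $f_E$ and $f_{E'}$ compute the two functions $f_{P'}$ on any prescribed arc. So these two functions agree.

Finite configurations can be transported across $\Lambda$. Hence the two functions $f_{P'}$ agree on the other side as well. Now let $P'$ grow. ∎

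**Lemma 3.4 (maximum principle).** *Let $\mathcal C$ be the part in $|\lambda|\le3$ of a closed complex curve in a slice $\tau=\mathrm{const}$. Suppose a structure is defined near $\mathcal C$, and (S) holds with constant $C$ near $\mathcal C\cap\{|\lambda|=3\}$. Then $\|\gamma\|\le C|Z_\gamma(b)|$ whenever $b\in\mathcal C$ and $\gamma$ is active arbitrarily near $b$.*

*Proof.* Use the Euclidean norm in the coordinates $(\tau,\lambda)$. Let $\mathrm{Act}(b)$ be the set of charges active arbitrarily near $b$.

We claim that each $\gamma=(a,c)\in\mathrm{Act}(b)$ either lies in $\mathrm{Act}(b')$ for all $b'$ near $b$, or is subdivided at $b$ into at least two members of $\mathrm{Act}(b)$. If the first alternative fails, there are regular points $b',b''$ arbitrarily near $b$, with $\gamma$ active at $b'$ and inactive at $b''$.

- If $b\notin\Lambda$, join them by a path of regular points near $b$. By (W1), $\gamma$ splits somewhere on this path. By (S), the pieces lie in a finite set and have lengths bounded below. Pass to the limit.
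- If $b\in\Lambda$, write $f=f_E$. By (W3), at $b''$ there is a monotone arc close to the segment with $f_{[a,c]}\ne0$. Apply (A3) to a thin neighbourhood of the segment in the finite configuration $[a,c]$. This gives a chain of at least two charges active at $b''$, whose ends lie on the segment at $b$. Pass to the limit.

This proves the claim. For $\epsilon>0$, consider
$$\psi(\gamma,b)=\frac{\|dZ_\gamma(b)\|}{|Z_\gamma(b)|^{1+\epsilon}},\qquad b\in\mathcal C,\ \gamma\in\mathrm{Act}(b).$$
By (S) and compactness, $\psi\to0$ as $\|\gamma\|\to\infty$. So $\psi$ attains its maximum, unless there is nothing to prove.

At a maximum, $\gamma$ cannot be subdivided. Otherwise some piece would have at least the same ratio $\|\gamma\|/|Z_\gamma|$ and strictly smaller length. By the claim, $\gamma$ persists nearby.

The function $\log\psi(\gamma,\cdot)$ is subharmonic on $\mathcal C$. So the set of interior points where the maximum is attained is open and closed. There are no compact curves in a ball, so the maximum is attained on $|\lambda|=3$. Let $\epsilon\to0$. ∎

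**Lemma 3.5 (uniform extension).** *Let $p\in B$, with $\lambda\neq0$, and let $C>0$. There is a neighbourhood $\Omega$ of $p$ with the following property. Let $p'$ be sufficiently close to $p$, with $p'\in\Lambda$ if $p\in\Lambda$. Then any structure near $p'$ that satisfies (S) with constant $C$ extends to $\Omega$.*

*Proof.* Use the linear coordinates $(Z_j,\lambda)$ and their norm.

*Case $p\in\Lambda$.* Consider the charges with $\|\gamma\|\le2C|Z_\gamma(p)|$. Their directions accumulate only at the period line. Choose a line $\mathbb Re^{i\theta}$ making a positive angle with all of them and with the period line. Choose $\Omega$ so small that this remains true on $\Omega$, and that these charges include every charge satisfying the $C$-bound somewhere in $\Omega$.

Apply (F) and Lemma 3.2 at a generic point of $\Lambda$ near $p'$. We get collections positive at phases close to $\theta$ and $\theta+\pi$. By (W2), both are positive throughout $\Omega$. Their arc functions agree near $p'$ on both sides of $\Lambda$, hence on $\Omega$. They give the extension.

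*Case $p\notin\Lambda$.* We may take $p'$ generic. Take a ball about $p'$ of fixed radius $r\le1/(2C)$ that avoids $\Lambda$. Transport $f$ along radii consisting of regular points.

Let $\gamma$ be active at the end $p''$ of such a path, and follow it backwards. By (W1), it stays active until it splits, and then we follow the pieces. On this compact path, all charges satisfy $|Z_\gamma|\ge\epsilon\|\gamma\|$ for some $\epsilon>0$. So the total length of the pieces stays bounded, and only finitely many splittings occur.

We reach $p'$ with active pieces $\gamma_j$. Put $S=\sum\|\gamma_j\|\ge\|\gamma\|$. Then
$$S\le C\sum|Z_{\gamma_j}(p')|\le C\big(|Z_\gamma(p'')|+rS\big).$$
Hence $\|\gamma\|\le2C|Z_\gamma(p'')|$.

In particular, $\gamma$ is inactive when a radius approaches the hyperplane $Z_\gamma=0$. By (A1), the meridian attached along that radius acts trivially on $f$. Such meridians generate the fundamental group of the regular part of the ball. So $f$ extends, and it satisfies (S) with constant $2C$. ∎

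Define the *shell* to be $B\cap\{1<|\lambda|<4\}$.

Fix $\tau_0$. Multiplying $\Delta$ by a unit if necessary, assume that $\Delta(\tau_0,\cdot)$ is not constant. Let $\Sigma$ be the finite set consisting of $0$, $\Delta(\tau_0,0)$, and the critical values of $\Delta(\tau_0,\cdot)$ on $|\lambda|\le4$. For $\zeta\notin\Sigma$, put
$$\mathcal C_\zeta=\{(\tau_0,\lambda):|\lambda|\le3,\ \Delta=\zeta\}.$$

**Proposition 3.6 (Hartogs extension).** *Suppose a structure is given on the shell. For every $\zeta\notin\Sigma$ there is a unique germ of structure along $\mathcal C_\zeta$ that agrees with it where $|\lambda|\ge2$. These germs are compatible as $\zeta$ varies. They satisfy (S) with a constant depending only on a positive lower bound for $|\zeta|$.*

*Proof.* Call $\zeta$ good if the germ exists. Every component of $\mathcal C_\zeta$ meets $|\lambda|=3$, so Lemma 3.3 gives uniqueness and compatibility. Lemma 3.4, applied to $\mathcal C_\zeta$ and to all nearby level curves in nearby slices, gives the uniform constant.

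The good set is open. It contains all large $\zeta$, for which $\mathcal C_\zeta$ is empty. Since $\mathbb C\setminus\Sigma$ is connected, it remains to show that the good set is closed.

Let good values $\zeta_k$ tend to $\zeta\notin\Sigma$, and let $p\in\mathcal C_\zeta$. The ratio $[\lambda_1:\lambda_2]$ is not constant on $\mathcal C_\zeta$ near $p$, since otherwise $\zeta=\Delta(\tau_0,0)$. So if $p\in\Lambda$, Hurwitz's theorem gives points of $\mathcal C_{\zeta_k}\cap\Lambda$ tending to $p$. Thus Lemma 3.5 applies at every $p$.

Near $p$, the nearby level curves are connected discs, because $\zeta$ is a regular value. By compactness and Lemma 3.3, there is $r>0$ such that, for large $k$, the germ at each point of $\mathcal C_{\zeta_k}$ extends to the $r$-ball about that point. The curve $\mathcal C_\zeta$ is a small smooth displacement of $\mathcal C_{\zeta_k}$, apart from the boundary, where we use the given structure. Carrying the extended germs along this displacement shows that $\zeta$ is good. ∎

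## 4. A structure on the shell

Call $(b,\theta)$ *generic* if $b\notin\Lambda$ and the heights are distinct. Consider a family of positive collections, indexed by the generic points of an open set of pairs $(b,\theta)$. Call it *coherent* if near each point there are finitely many non-pure charges, with $Z_\gamma\ne0$, such that the family changes only when one of them becomes horizontal, and then by simple mutation.

Near any $(b,\theta)$, a coherent family defines a single family of arc functions, by Lemma 3.1. It equals $f_E$ for a collection $E$ that is positive at $b$ for a phase close to $\theta$.

### 4.1. Gluing along attracting sets

Fix a cocharacter $\xi_0\neq0$. For a component $F$ of its fixed locus, let $\mathcal N_F^\pm$ be the positive and negative parts of the normal bundle. Let $\pi:S_F\to F$ be the Białynicki-Birula stratum tangent to $\mathcal N_F^+$. Call $F'$ *lower* than $F$ if $H_{F'}(\xi_0)<H_F(\xi_0)$. The boundary of $S_F$ lies in lower strata.

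Suppose $P=\bigsqcup P_F$, the heights are distinct, and each $F$ carries a positive collection $(G_a)_{a\in P_F}$. The *constituents* of an object are the labels that occur in its semiorthogonal filtration. We assume:

**(H)** Tensoring with a line bundle summand of $\mathcal N_F^-\oplus(\mathcal N_F^+)^\vee$ sends each $G_a$ to an object whose constituents are strictly lower than $a$. Tensoring with its inverse gives strictly higher constituents.

Let $\mathrm{lo}_F(E)$ be the least height of a constituent of $E|_F$. Let $\mathrm{hi}_F(E)$ be the greatest height of a constituent of $E|_F\otimes\det\mathcal N_F^-$. Put $\mathrm{lo}=\min_F\mathrm{lo}_F$ and $\mathrm{hi}=\max_F\mathrm{hi}_F$.

For $a\in P_F$, let $I_a$ be the pushforward of $\pi^*G_a$ from $S_F$ to the complement of the lower strata.

**Lemma 4.1.** *There is a unique extension $E_a$ of $I_a$ to $X$ such that*
$$\mathrm{hi}_{F'}(E_a)<y(a)<\mathrm{lo}_{F'}(E_a)\quad\text{for all }F'\text{ lower than }F.\tag{4.1}$$
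*The $E_a$ form a positive collection. For any object, $\mathrm{lo}$ and $\mathrm{hi}$ are the least and greatest heights of its constituents in this collection.*

*Proof.* Filter by local cohomology along the strata, and then by order of vanishing along each $F$, as in [HL, §3]. This gives $\operatorname{RHom}(E,E')$ a finite filtration whose pieces are, up to shift,
$$\operatorname{RHom}_F\Big(E|_F,\ E'|_F\otimes\det\mathcal N_F^-\otimes\operatorname{Sym}^j\big(\mathcal N_F^-\oplus(\mathcal N_F^+)^\vee\big)\Big).\tag{4.2}$$
By (H), the contribution of $F$ vanishes if $\mathrm{hi}_F(E')<\mathrm{lo}_F(E)$. The restriction $I_a|_F$ is filtered by shifts of $G_a\otimes\bigwedge^j(\mathcal N_F^-)^\vee$. Hence $\mathrm{lo}_F(I_a)=\mathrm{hi}_F(I_a)=y(a)$.

We extend over one lower stratum $S_{F'}$ at a time, starting from any extension $E$. Suppose the lowest constituent $c$ of $E|_{F'}$ has $y(c)<y(a)$. By adjunction and (H), $\operatorname{Hom}^\bullet(E,I_c)=\operatorname{Hom}^\bullet(E|_{F'},G_c)$. Replace $E$ by the fibre of
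$$E\to\operatorname{Hom}^\bullet(E,I_c)^*\otimes I_c.\tag{4.3}$$
This replaces $c$ by finitely many constituents, higher by at least a fixed amount. After finitely many steps, $\mathrm{lo}_{F'}>y(a)$.

Dually, suppose the highest constituent $c$ of $E|_{F'}\otimes\det\mathcal N_{F'}^-$ has $y(c)>y(a)$. Take the cone of $\operatorname{Hom}^\bullet(I_c,E)\otimes I_c\to E$. This preserves $\mathrm{lo}_{F'}>y(a)$, and finitely many such steps give (4.1).

By (4.2), the lower strata contribute nothing to morphisms between two extensions satisfying (4.1). This gives uniqueness and exceptionality. Since $\mathrm{lo}(E_a)=\mathrm{hi}(E_a)=y(a)$, formula (4.2) also gives positivity. The $I_c$ generate the objects supported on their stratum, so the $E_a$ generate $D^b_T(X)$.

Finally, $\mathrm{lo}(E)$ is at least the height of the lowest constituent $c$ of $E$. Equality holds by (4.2), because $\operatorname{Hom}^\bullet(E,E_c)\neq0$. The argument for $\mathrm{hi}$ is dual. ∎

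**Lemma 4.2.** *Suppose the collections $G$ form coherent families satisfying (H). Assume also the following.*

- **(B)** *For each $a$, the weights of the fibres $E_a|_x$ are locally bounded in the parameters.*
- **(R)** *Let $F'$ be lower than the component of $a$. Suppose $c$ is a constituent of $E_a|_{F'}$ or of $E_a|_{F'}\otimes\det\mathcal N^-_{F'}$, at generic parameters tending to a point where $y(c)=y(a)$. Then at that point $c$ is strictly to the right of $a$.*

*Then the collections $E$ form a coherent family.*

*Proof.* By (B), condition (4.1) involves locally finitely many charges. So $E$ changes only when one of these becomes horizontal, or when some $G$ mutates. These charges are not pure. By (R) and the coherence of $G$, they have $Z_\gamma\ne0$.

Consider a generic crossing of a pair $a,c$, with $c$ on the right. By (R) and the uniqueness in Lemma 4.1, only $E_a$ and its translates can change. The functions $\mathrm{lo}$ and $\mathrm{hi}$ of a fixed object are continuous across the crossing. By the last statement of Lemma 4.1, the new object lies in $\langle E_a,E_c\rangle$. It is exceptional, and semiorthogonal to $E_c$ in the new order. So it is the mutation of $E_a$ through $E_c$. ∎

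The next lemma will be used to verify (B) and (R).

**Lemma 4.3.** *Let $E$ be defined near an edge from $x$ to $x'$, with weight $w$ at $x$, and suppose $E|_x\ne0$. Let $\eta\in\mathfrak t_{\mathbb R}$ be nonzero with $w(\eta)=0$. Then at least one of the following holds.*

1. *The maximum of $\eta$ on the weights of $E|_x$ is also the value of $\eta$ on a weight of $E|_{x'}$.*
2. *Two of the weights of $E|_x$ that maximize $\eta$ differ by $kw$, with $k\ge1$.*

*Proof.* On the edge, $E$ splits according to the weights of $(\ker w)^0$. If the summand attaining the maximum vanishes at $x'$, it is a sum of shifts of sheaves $t^n\otimes\mathcal O/\mathfrak m_x^k$. Such a sheaf has weights $n$ and $n-kw$ at $x$. ∎

**Corollary 4.4.** *Let $\xi\in\mathfrak t_{\mathbb R}$, and let $w_1,\dots,w_r$ be the weights at $x$ that are negative on $\xi$. Suppose the $\xi$-values of the weights of $E|_x$ lie in a subinterval of $[-R,R]$ of length less than $\sum|w_j(\xi)|$. Suppose the weights of $E$ at the other ends of these $r$ edges have norm at most $R$. Then the weights of $E|_x$ have norm at most $CR$, where $C$ depends only on $X$ and $\xi$, locally uniformly for $\xi$ off the walls.*

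*Proof.* Fix $\eta_0$ independent of $\xi$, and fix a sign. Choose $\eta_j\in\pm\eta_0+\mathbb R\xi$ with $w_j(\eta_j)=0$. The $\eta_j$ are distinct, by the GKM condition. The corresponding faces of the weight polygon of $E|_x$ have non-overlapping $\xi$-projections.

So alternative 2 of Lemma 4.3 cannot hold for every $j$. For some $j$, alternative 1 bounds $\eta_j$, and hence $\pm\eta_0$, from above. ∎

### 4.2. Away from the walls

Choose one weight $\alpha$ for each wall. Let $U$ be the part of the shell where all $|\alpha|>Q^{1/4}$. Consider the pairs $(b,\theta)$ with $b\in U$ and with $\xi=\operatorname{Re}(e^{-i\theta}\lambda)$ on no wall.

For $\varphi\in\mathbb R$, let $u_x^\varphi$ be $u_x$ with the branches $|\arg w-\varphi|<\pi$. Put $Z^\varphi(x,n)=u_x^\varphi-2\pi i\,n(\lambda)$, and label $P$ so that $Z(x,n)=Z^{\theta-\pi/2}(x,n)$. Take $\xi_0$ in the same chamber as $\xi$. Then
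$$Z^{\theta+\pi/2}(x,n)=Z(x,\,n+\det\mathcal N_x^-).\tag{4.4}$$
Put $G_{(x,n)}=t^n$. Condition (H) is clear, so Lemma 4.1 gives collections $E$.

For any nonzero object $E$, define
$$h_E(\varphi)=\max\{-\operatorname{Re}(e^{-i\varphi}Z^\varphi(x,n)):\ x\in X^T,\ n\text{ a weight of }E|_x\}.$$

**Lemma 4.5.** *At generic parameters, $h_{E_a}(\varphi)=-\operatorname{Re}(e^{-i\varphi}Z(a))$ for $|\varphi-\theta|\le\pi/2$. The collections $E$ form a coherent family.*

*Proof.* The function $h_E$ is continuous and piecewise sinusoidal. We claim that all its corners are convex.

A concave corner can arise only at a phase $\varphi_0$ where $e^{-i\varphi_0}w<0$ for a weight $w$ at some $x$. Since $b\notin\Lambda$, there is at most one such $w$ for each $x$. There $\log w$ jumps by $2\pi i$, and the derivative of $-\operatorname{Re}(e^{-i\varphi}u_x^\varphi)$ drops by $2\pi|w|$.

Let $x'$ be the other end of the edge. Corresponding normal weights at $x$ and $x'$ differ by multiples of $w$, so their branches at $\varphi_0$ match. Lemma 2.2 near the walls, and the boundedness of $v_x$ elsewhere, give
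$$\operatorname{Re}\frac{u_x-u_{x'}}w=\log\frac{Q^d}{|w|^2}+O(1)<-1\quad\text{on }U.\tag{4.5}$$

Apply Lemma 4.3 with $\eta=-\operatorname{Im}(e^{-i\varphi_0}\lambda)$. In case 1, inequality (4.5) shows that $x'$ contributes strictly more to $h_E(\varphi_0)$ than $x$ does, so $x$ is irrelevant near $\varphi_0$. In case 2, the maximum over $n$ has a derivative jump of at least $2\pi|w|$, which compensates the drop. This proves the claim.

Thus $h''+h\ge0$ as a measure, for $h=h_{E_a}$. By (4.4),
$$\int_{\theta-\pi/2}^{\theta+\pi/2}\cos(\varphi-\theta)\,(h''+h)=h(\theta+\tfrac\pi2)+h(\theta-\tfrac\pi2)=\mathrm{hi}(E_a)-\mathrm{lo}(E_a)=0 .$$
So $h$ is a single sinusoid on this interval. Near $\theta-\pi/2$ the maximum is attained by $a$. This proves the formula.

Condition (B) follows from (4.1) and Corollary 4.4, by induction down the strata.

For (R), let $c$ be as in that condition. The formula gives $\operatorname{Re}\big(e^{-i\varphi}(Z(c)-Z(a))\big)\ge0$ for $\varphi$ in an interval, of locally uniform length, at one end of $[\theta-\frac\pi2,\theta+\frac\pi2]$. The same holds after moving the orbit of $c$ to the left by a small fixed amount, because this changes no height and leaves the left side of (4.5) negative. In the limit $y(c)=y(a)$, we conclude that $c$ is strictly to the right of $a$. Lemma 4.2 now applies. ∎

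### 4.3. Near a wall

Let $V_\alpha$ be the part of the shell where $|\alpha|<2Q^{1/4}$. Let $\xi_0$ be either primitive cocharacter with $\alpha(\xi_0)=0$. Choose a real linear form $\beta$ with $\beta(\xi_0)=1$. Then $\lambda=\beta\xi_0+O(Q^{1/4})$ on $V_\alpha$.

Let $d_{\max}$ be the largest degree of an edge. Call $(b,\theta)$ *allowed* if $|\arg(e^{-i\theta}\beta)|<\pi/4$ and at least one of the following holds:
$$|\arg(e^{-i\theta}\alpha)|<\tfrac{3\pi}8,\qquad|\arg(-e^{-i\theta}\alpha)|<\tfrac{3\pi}8,\qquad|\alpha|<Q^{d_{\max}}.\tag{4.6}$$

Put $\ell=|\log Q|$. All $O$-constants below are independent of $Q$. In our constructions, replacing $\theta$ by $\theta+2\pi$ tensors every object by $K_X$. This does not change arc functions, so we may take $\theta$ bounded.

**Collections on an edge.** Let $F$ be an edge fixed by $\xi_0$. Its weight at one end $x$ is a positive multiple of $\alpha$, and in this discussion we call that weight $\alpha$. In Lemma 2.2, use the normal branches of §4.2.

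The *thimble* of a critical point $s$ is the steepest ascent curve along which $\mathcal W-\mathcal W(s)\in e^{i\theta}\mathbb R_{\ge0}$. Its possible ends are
$$R_j:\ s\to+\infty+i(\theta+2\pi j),\qquad R'_j:\ s\to-\infty+i(\operatorname{Im}\log q-\theta+2\pi j).$$

We use the standard description of equivariant sheaves on $\mathbb P^1$ by arcs.

- The arc $R_jR'_{j'}$ represents the line bundle with weight $j\alpha$ at $x$ and weight $j'\alpha$ at $x'$.
- The arc $R_jR_{j'}$ represents the indecomposable torsion sheaf at $x$ whose derived fibre has weights $j\alpha$ and $j'\alpha$. The same holds for $R'_jR'_{j'}$ at $x'$.

The sequences $0\to\mathcal O(-kx)\to\mathcal O\to\mathcal O/\mathfrak m_x^k\to0$, their analogues at $x'$, and their twists give the following rules. Non-crossing arcs without a common end are orthogonal. Arcs with one common end have a one-dimensional $\operatorname{Hom}^\bullet$, directed towards the arc on which $-\operatorname{Im}(e^{-i\theta}\mathcal W)$ is greater at that end. Its cone is the concatenated arc.

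Let $G_{(s,n)}$ be the sheaf of the thimble of $s$, tensored by $t^n$. We represent labels with $\operatorname{Im}s$ bounded, and call $|n|$ the *size* of the label.

**Lemma 4.6.** *For allowed parameters, the $G_a$ form a coherent family of collections on $F$. For $|q|\ll|\alpha|^2$, it is the family of §4.2 for $\mathbb P^1$. Labels of size $O(\ell)$ have objects with weights $O(\ell)$. Objects with weights $O(\ell)$ have constituents of size $O(\ell)$.*

*Proof.* Along a thimble, $\operatorname{Im}(e^{-i\theta}\mathcal W)$ is constant. If $\operatorname{Re}(e^{-i\theta}\alpha)\ne0$, this bounds $\operatorname{Im}s$ in any vertical strip. Outside a wide strip, the flow is close to that of a single exponential. If $|\alpha|^2\ll|q|$, the rescaled flow is a small perturbation of that of $\cosh$, whose broken thimbles have bounded imaginary part. So in all allowed cases generic thimbles have ends as above, and these ends are locally bounded.

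Generic thimbles are disjoint and form a basis of relative homology. So they form a periodic spanning tree on the set of ends, with two orbits of arcs. Up to characters, the two objects are therefore $\{\mathcal O(k),\mathcal O(k+1)\}$ or $\{\mathcal O(k),\mathcal O_{\mathrm{pt}}\}$. These generate, and they are positive by the rules above.

A thimble changes when it runs into a critical point to its right. It is then concatenated with the thimble of that point, which is the simple mutation. This proves coherence.

For $|q|\ll|\alpha|^2$, the family of §4.2 for $\mathbb P^1$ is coherent too. So it suffices to compare the two families at one point of each of the regions $\pm\operatorname{Re}(e^{-i\theta}\alpha)>0$. By symmetry we may take $\theta=0$, $\alpha>0$ and $\log q$ real. The thimbles labelled $(x,0)$ and $(x',0)$ are then $R_0R_0'$ and $R_0'R_1'$. They give $\mathcal O$ and $\mathcal O_{x'}$. These satisfy (4.1), since $y(x',0)-y(x,0)=\pi\alpha$.

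In this range, (4.1) gives $|k|\le C(1+|\log(q/\alpha^2)|)=O(\ell)$, and the same bound on the weights of $G_{(s,0)}$. The remaining range $|\alpha|^2\le C|q|$ is relatively compact after rescaling by $|q|^{1/2}$, so the ends are bounded there.

Finally, every object is a sum of shifts of indecomposable sheaves. Each such sheaf is built from the thimbles on the path in the tree that joins its ends. This gives the last bound. ∎

**Gluing.** At isolated fixed points of $\xi_0$, take $G_{(x,n)}=t^n$ as before.

**Lemma 4.7.** *For small $Q$, conditions (H), (B) and (R) hold at allowed parameters. So Lemma 4.1 gives a coherent family. Over $U$ it agrees with the family of §4.2.*

*Proof.* Let $c\in P_F$ be a label with $|n|=O(\ell)$. The object $G_c$ has $\xi_0$-weight $n(\xi_0)$, and
$$y(c)=y_F+\rho\,n(\xi_0)+O(\ell Q^{1/4}),\qquad\rho=2\pi\operatorname{Re}(e^{-i\theta}\beta).\tag{4.7}$$
Here $y_F=O(\ell)$, and $\rho$ is bounded below by a positive constant. Together with Lemma 4.6, this proves (H).

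Let $a$ have bounded size. We show by induction down the strata that the weights of $E_a$ are $O(\ell)$. At the next component $F'$, choose the integer $j$ for which $y_{F'}+\rho j$ is closest to $y(a)$. Then $j=O(\ell)$. Put $\omega=-\det\mathcal N_{F'}^-(\xi_0)$.

The window theorem [HL, Thm. 2.10] gives an extension $E^0$ across $S_{F'}$ whose $\xi_0$-weights on $F'$ lie in $[j,j+\omega)$. By Corollary 4.4, its $T$-weights on $F'$ are $O(\ell)$. So (4.7) applies to its constituents.

It follows that $\mathrm{hi}_{F'}(E^0)<y(a)$, and that only constituents of $\xi_0$-weight $j$ can lie below $y(a)$. Remove these by (4.3). This introduces only constituents of larger $\xi_0$-weight and of size $O(\ell)$, and it preserves $\mathrm{hi}_{F'}<y(a)$. The result satisfies (4.1) and has weights $O(\ell)$. This completes the induction and proves (B).

For $c$ as in (R), we now have
$$Z(c)-Z(a)=\beta\Big(\ell\,(H_F-H_{F'})(\xi_0)-2\pi i\,n(\xi_0)\Big)+O(1).$$
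So $\operatorname{Re}\big((Z(c)-Z(a))/\beta\big)>0$. Since $|\arg(e^{-i\theta}\beta)|<\pi/4$, this gives (R).

Over $U$, Lemmas 4.1 and 4.6 show that the two constructions have the same functions $\mathrm{lo}$ and $\mathrm{hi}$. These determine $E_a$ up to shift. ∎

### 4.4. Assembling the pieces

**Proposition 4.8.** *There is a structure on the shell that equals $f_E$ for all the collections of §4.2.*

*Proof.* Let $U^\pm$ be the two components of $U\setminus\Lambda$. Fix a chamber in $\mathfrak t_{\mathbb R}$. For $b\in U^\pm$, the phases with $\xi$ in this chamber form a nonempty interval modulo $2\pi$. So each chamber defines a transport-invariant family of arc functions on $U^+\cup U^-$. This family extends across those points of $U\cap\Lambda$ at which $\lambda$ is a complex multiple of a vector in the chamber.

Now fix a wall and a sign of $\xi_0$. The three conditions in (4.6) define families on the two sectors $|\arg(\pm\alpha/\beta)|<5\pi/8$ of $V_\alpha$, and on the central region $|\alpha|<Q^{d_{\max}}$. They agree on the central region. Each of the two overlaps of the sectors is connected, avoids $\Lambda$, and meets the central region. So the three families glue on $V_\alpha$.

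By Lemma 4.7, the glued family agrees on the connected sets $V_\alpha\cap U^\pm$ with the families of both chambers adjacent to $\xi_0$. Hence adjacent chambers define the same family on $U^\pm$. Therefore all chambers, all walls and both signs of $\xi_0$ define one family on the shell.

This family is locally of the form $f_E$, so (S) holds. Opposite chambers, and the two signs of $\xi_0$, supply the two half-circles in (F). ∎

## 5. The full exceptional collection

By part 1, we can choose $\tau_0$ with $(\tau_0,0)\in B$ and with $u_1,\dots,u_N$ distinct. Fix $\xi_1\in\mathfrak t_{\mathbb R}$ on no wall, with $|\xi_1|=5/2$. Choose $\lambda_0=e^{i\theta_0}\xi_1$ so that $\Delta(\tau_0,\cdot)$ has no zero on the segment $[0,\lambda_0]$. Choose $\theta$ near $\theta_0$ so that the $u_i$ have distinct heights, and number them by increasing height.

Let $C$ be the constant of Proposition 3.6 for a lower bound of $|\Delta|$ near this segment. Choose $r>0$ small in terms of $C$.

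Perturb the segment from $\lambda_0$ to $r\lambda_0$ very slightly, so that it avoids $\Delta^{-1}(\Sigma)$. By Propositions 3.6 and 4.8, there is a structure near the perturbed path that satisfies (S) with constant $C$. Perturb once more, to a generic real-analytic path of regular points in $B$.

Start with the collection of §4.2 and follow the path at the phase $\theta$. As in Lemma 3.2, an arrow that becomes horizontal is a single non-pure active charge. By (O), these charges belong to a finite set. So after finitely many simple mutations, we reach a collection $E$ that is positive at the endpoint. Its arc function is that of the structure.

Near $(\tau_0,0)$, write $Z(i,n)=Z_i-2\pi i\,n(\lambda)$, where $Z_i=u_i$ at $\lambda=0$. A charge $\gamma$ from the $i$-th orbit to the $j$-th satisfies
$$|Z_\gamma-(u_j-u_i)|\le C_1|\lambda|\,\|\gamma\|.$$
If $\gamma$ is active at the endpoint, then also $\|\gamma\|\le C|Z_\gamma|$. For small $r$, these inequalities give
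$$\|\gamma\|\le2C|u_j-u_i|.$$
In particular $i\ne j$, and $Z_\gamma=u_j-u_i+O(r)$ throughout $|\lambda|\le3r$.

By (W2), every arrow therefore goes from an orbit $i$ to an orbit $j>i$. Moreover, $E$ is positive throughout $|\lambda|\le3r$, including at $\lambda=0$.

Put $E_i=E_{(i,0)}$. The non-equivariant Ext groups are
$$\operatorname{Ext}_X^\bullet(E_i,E_j)=\bigoplus_{n\in M}\operatorname{Hom}^\bullet(E_i\otimes t^n,E_j).$$
So they equal $\mathbb C$ for $i=j$ and vanish for $i>j$. The $E_i\otimes t^n$ generate $D^b_T(X)$, which contains all powers of an ample line bundle. Hence $E_1,\dots,E_N$ is a full exceptional collection in $D^b(X)$. This proves part 2. ∎

## 6. Asymptotics

Let $E$ be a collection, and choose orbit representatives $a_1,\dots,a_N$. Let $Y(z)$ be the matrix with columns $e^{Z(a_j)/z}s_{E_{a_j}}$. Consider the following property at $(b,\theta)$.

**(P)** $Y$ is bounded as $z\to0$ in $|\arg z-\theta|\le\pi/2$, and $\det Y$ does not depend on $z$.

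**Lemma 6.1.** *The collections of §4.2 satisfy (P) on a nonempty open set of parameters, in each chamber of $\xi$.*

*Proof.* Take $\lambda\in K$, and parameters near a generic point. Consider a ray $\arg z=\varphi$ that is parallel to no weight. By Lemma 2.1, the bracket in (2.1) is bounded along it. Stirling's formula gives
$$\mathsf G(w)\sim(2\pi z/w)^{1/2}e^{(w\log w-w)/z},\qquad|\arg w-\varphi|<\pi.$$
So (2.4) gives $|s_E|\le Ce^{h_E(\varphi)/|z|}$. By Lemma 4.5, $Y$ is bounded on every such ray in the half-plane. This includes the two boundary rays.

We also have $|Y|\le Ce^{C/|z|}$ on a sequence of arcs $|z|=r_j\to0$ chosen away from the points $\pm w/k$. Since $Y$ is holomorphic by Lemma 2.3, the Phragmén–Lindelöf principle, in sectors of opening less than $\pi$, gives boundedness on the half-plane.

Next we compute the determinant. Liouville's formula gives $\det L=e^{-\sum v_x/z}$. Take the representatives $(x,0)$. The matrix $\mathrm{ch}_{x'}(E_{(x,0)})$ is triangular, with diagonal entries $\prod_{w(\xi)<0}(1-e^{-2\pi iw/z})$. So an edge whose $\xi$-negative weight is $w$ contributes
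$$\mathsf G(w)\,\mathsf G(-w)\,(1-e^{-2\pi iw/z})=-2\pi i\,\frac zw\,e^{-\pi iw/z}.$$
It also contributes $w\log(-w)-w\log w=\pi iw$ to $\sum_xZ(x,0)$. There are $\nu N/2$ edges. So all exponentials and all powers of $z$ cancel. ∎

**Lemma 6.2.** *Suppose (P) holds on a nonempty open set of parameters at which $E$ is positive. Then it holds on the whole connected domain of positivity containing that set, including points with $\lambda=0$. It also passes across simple mutations.*

*Proof.* The statement about $\det Y$ follows by analytic continuation, and because mutations are unimodular. Let $g$ be the matrix of the Poincaré pairing. By (2.5),
$$J(z):=Y(e^{-\pi i}z)^{\mathsf T}g\,Y(z)=1+\sum_{\text{arrows }\gamma}A_\gamma e^{Z_\gamma/z},\tag{6.1}$$
with constant matrices $A_\gamma$. By positivity, $J-1$ decays exponentially along $\arg z=\theta+\pi/2$. In particular $\det Y\ne0$. So $Y^{-1}$ is bounded wherever $Y$ is.

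*Changing the phase.* Suppose no arrow decreases height for any phase in a short closed interval. Then $J$ is bounded on the corresponding sector. By (6.1), property (P) at one of these phases implies (P) at all of them.

*Changing $b$.* On the opposite half-plane, put $Y_-(z)=\big(Y(e^{-\pi i}z)^{\mathsf T}g\big)^{-1}$. On the two rays separating the half-planes, $Y_-^{-1}Y$ equals $J(z)$ and $J(-z)^{\mathsf T}$ respectively.

Cut off this jump matrix so that it equals $1$ outside a small disc. It is then close to $1$ in a Hölder norm, locally uniformly in $b$, and it is holomorphic in $b$. Birkhoff factorization near the identity writes it as $\Theta_-^{-1}\Theta_+$. The factors are holomorphic in their half-planes and in $b$, and they are bounded with bounded inverses.

The matrices $Y\Theta_+^{-1}$ and $Y_-\Theta_-^{-1}$ glue to a holomorphic function on a punctured disc. Property (P) says that its negative Laurent coefficients vanish. These coefficients are holomorphic in $b$, so (P) propagates by the identity theorem.

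*Mutation.* At a simple mutation, let $c$ be to the right of $a$. Up to sign, the column of $a$ changes by a constant multiple of $e^{(Z(a)-Z(c))/z}$ times the column of $c$. At the crossing this factor is bounded on the closed half-plane. So (P) holds for the mutated collection at the crossing. By changing the phase, it holds on an open set beyond it. ∎

*Proof of part 3.* The collection at the start of the path in §5 belongs to the coherent family of §4.2. Within that family, it is joined by finitely many simple mutations to a collection as in Lemma 6.1. By Lemma 6.2, the final collection of §5 satisfies (P) at $(\tau_0,0)$.

So at $\mathbf t=\tau_0+H\log Q$, the function $e^{u_i/z}s_{E_i}$ is bounded on $|\arg z-\theta|\le\pi/2$. By [GGI, Prop. 2.5.1], there is a basis of flat sections $\mathsf y_j$ with $e^{u_j/z}\mathsf y_j\to\Psi_j$ on a slightly larger sector.

Expand $s_{E_i}$ in this basis. The $u_j$ have distinct heights, so boundedness on the two boundary rays forces $s_{E_i}=c_i\mathsf y_i$. By (2.5), $c_i^2=\chi(E_i,E_i)=1$. Shifting $E_i$ if necessary, we get $s_{E_i}=\mathsf y_i$.

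This proves Gamma conjecture II at one point and one phase. The semisimple locus is connected, and the asymptotic basis changes by mutations as $(\mathbf t,\theta)$ varies. So the conjecture holds at every semisimple point and every admissible phase [GGI, §4.6]. ∎

## References

- [CDG] G. Cotti, B. Dubrovin, D. Guzzetti, *Helix structures in quantum cohomology of Fano varieties*, Lecture Notes in Math., Springer, 2024.
- [CG] T. Coates, A. Givental, Quantum Riemann–Roch, Lefschetz and Serre, *Ann. of Math.* 165 (2007).
- [D] B. Dubrovin, Geometry and analytic theory of Frobenius manifolds, *Proc. ICM* 1998.
- [FL] H. Fan, Y.-P. Lee, On Gromov–Witten theory of projective bundles, arXiv:1607.00740.
- [FZ] B. Fang, P. Zhou, Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry, arXiv:1903.05300.
- [G] A. Givental, Elliptic Gromov–Witten invariants and the generalized mirror conjecture, in *Integrable systems and algebraic geometry*, World Scientific, 1998.
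- [GGI] S. Galkin, V. Golyshev, H. Iritani, Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures, *Duke Math. J.* 165 (2016).
- [GMW] D. Gaiotto, G. Moore, E. Witten, Algebra of the infrared, arXiv:1506.04087.
- [HK] X. Hu, H.-Z. Ke, Gamma conjecture II for quadrics, *Math. Ann.* (2023).
- [HKLSo] J. Hu, H.-Z. Ke, C. Li, J. Song, Gamma conjectures for Milnor hypersurfaces, arXiv:2610.31150.
- [HKLSu] J. Hu, H.-Z. Ke, C. Li, Z. Su, Gamma conjecture II via global Gamma-I, arXiv:2606.07418.
- [HL] D. Halpern-Leistner, The derived category of a GIT quotient, *J. Amer. Math. Soc.* 28 (2015).
- [I1] H. Iritani, Convergence of quantum cohomology by quantum Lefschetz, *J. Reine Angew. Math.* 610 (2007).
- [I2] H. Iritani, Shift operators and toric mirror theorem, arXiv:1411.6840.
- [K] B. Kim, Quantum cohomology of flag manifolds $G/B$ and quantum Toda lattices, *Ann. of Math.* 149 (1999).
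- [Ka] Y. Kawamata, Derived categories of toric varieties, *Michigan Math. J.* 54 (2006).
- [KS] M. Kontsevich, Y. Soibelman, Stability structures, motivic Donaldson–Thomas invariants and cluster transformations, arXiv:0811.2435.
- [LLYZ] C. Li, Z. Liu, T. Y. Yu, C. Zhang, Convergence and semisimplicity of big quantum cohomology of flag varieties, arXiv:2610.28418.
- [Ma] A.-L. Mare, Relations in the quantum cohomology ring of $G/B$, arXiv preprint, 2002.
- [SK] A. Samokhin, W. van der Kallen, Highest weight category structures on rep(B) and full exceptional collections on generalized flag varieties over $\mathbb Z$, arXiv:2407.13653.
- [TV] V. Tarasov, A. Varchenko, Equivariant quantum differential equation, Stokes bases, and K-theory for a projective space, *Eur. J. Math.* 7 (2021).
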